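\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,enumitem,hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\DeclareMathOperator{\dom}{dom}
\DeclareMathOperator{\cod}{cod}
\newcommand{\defn}[1]{\textbf{#1}}
\newcommand{\N}{\mathbb N}
\newcommand{\cA}{\mathcal A}
\newcommand{\cD}{\mathcal D}
\newcommand{\cP}{\mathcal P}
\newcommand{\cQ}{\mathcal Q}
\newcommand{\cS}{\mathcal S}
\newcommand{\cY}{\mathcal Y}
\newcommand{\cZ}{\mathcal Z}
\newcommand{\Lw}{\mathcal L_{\omega_1\omega}}
\newcommand{\ang}[1]{\langle #1\rangle}

\begin{document}

\title{Haar systems of ideals and a Borel characterization\\ of groupoids of models}
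\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
A Haar system of ideals on a standard Borel groupoid is a translation-invariant Borel family of ccc $\sigma$-ideals on its fibers.
We prove that a standard Borel groupoid admits such a system iff it is Borel equivalent to an open quasi-Polish groupoid.
One further condition, on Borel colorings, then characterizes the groupoids of countable models of $\Lw$ theories.
This solves a problem of Chen, and removes the topological hypotheses from his duality between theories and groupoids.
It also follows that a standard Borel group with an invariant ccc Borel-on-Borel $\sigma$-ideal is Polishable, and that every strongly ccc-idealistic Borel equivalence relation is Borel bireducible with the orbit equivalence relation of a Polish group action.
\end{abstract}

\tableofcontents

\section{Introduction}
\label{sec:intro}

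The countable models of an infinitary theory, with their isomorphisms, form a standard Borel groupoid.
Building on the Joyal--Tierney and Moerdijk representation theorems, Chen \cite[Theorem~1.5]{C23} showed that this construction gives a contravariant equivalence of 2-categories
\begin{equation}
\label{eq:chen}
\{\text{countable $\Lw$ theories}\} \simeq \{\text{open non-Archimedean quasi-Polish groupoids}\},
\end{equation}
with interpretations on the left and Borel functors on the right.
Although the functors are merely Borel, the groupoids are required to carry a topology.
The last remark of \cite{C23} asks for a description of these groupoids, up to Borel equivalence, that refers only to their Borel structure.
We give such a description, both with and without the non-Archimedean restriction.

\subsection{Haar systems of ideals}

Let $G$ be a standard Borel groupoid, with objects $X \subseteq G$.
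For $A \subseteq G$ and $x \in X$, put $A^x := A \cap \cod^{-1}(x)$.

\begin{definition}
\label{def:haar}
A \defn{Haar system of ideals} on $G$ is a family $(I_x)_{x \in X}$, where $I_x$ is a proper $\sigma$-ideal of Borel subsets of $G^x$, such that:
\begin{enumerate}[label=(H\arabic*)]
\item $g \cdot I_{\dom g} = I_{\cod g}$ for all $g \in G$;
\item for each standard Borel $Z$ and Borel $B \subseteq Z \times G$, the set $\{(z,x) \mid (B_z)^x \in I_x\}$ is Borel;
\item each $I_x$ is ccc: there is no uncountable family of Borel sets outside $I_x$ whose pairwise intersections lie in $I_x$.
\end{enumerate}
\end{definition}

Examples are the meager ideals on the fibers of an open quasi-Polish groupoid, and the null ideals of a Haar system of measures.
In general the ideals need not resemble either of these.
In particular, we assume no Fubini property.

\begin{theorem}[see Section~\ref{sec:top}]
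\label{thm:main}
For a standard Borel groupoid $G$, the following are equivalent:
\begin{enumerate}[label=(\roman*)]
\item $G$ has a Haar system of ideals.
\item $G$ is Borel equivalent to an open quasi-Polish groupoid.
\item $G$ is Borel equivalent to the action groupoid of a Borel action of a Polish group.
\item $G$ is Borel equivalent to the groupoid of models, on the Urysohn sphere, of a sentence of continuous $\Lw$.
\end{enumerate}
\end{theorem}

The equivalence of (ii)--(iv) is due to Chen \cite{C19}, \cite{C25}; the new implication is (i)$\implies$(ii).
The two extreme cases of it are as follows.
A Borel equivalence relation is \defn{strongly ccc-idealistic} if, regarded as a groupoid, it has a Haar system of ideals.

\begin{corollary}
\label{cor:group}
A standard Borel group is Polishable iff it has a proper left-invariant ccc $\sigma$-ideal which is Borel on Borel, i.e., obeys \textup{(H2)}.
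\end{corollary}

\begin{corollary}
\label{cor:er}
A Borel equivalence relation is strongly ccc-idealistic iff it is classwise Borel isomorphic to the orbit equivalence relation of a free Borel action of a Polish group.
\end{corollary}

Here \emph{classwise Borel isomorphic} means that there are Borel reductions in both directions inducing mutually inverse maps between the quotients.

\subsection{Groupoids of countable models}

A subgroupoid $X \subseteq H \subseteq G$ has \defn{countable index} if each $G^x$ is a countable union of cosets $gH$.

\begin{definition}
\label{def:na}
$G$ is \defn{Borel non-Archimedean} if for every Borel $c : G \to \N$, there is a Borel subgroupoid $X \subseteq H \subseteq G$ of countable index, each of whose elements can be written as $ab^{-1}$ with $c(a) = c(b)$.
\end{definition}

\begin{theorem}[see Section~\ref{sec:models}]
\label{thm:models}
A standard Borel groupoid is Borel equivalent to the groupoid of countable models of a countable $\Lw$ theory iff it is Borel non-Archimedean and has a Haar system of ideals.
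Hence there is a contravariant equivalence of 2-categories
\[
\left\{\begin{gathered}
\text{countable $\Lw$ theories} \\
\text{$\Lw$ interpretations} \\
\text{$\Lw$-definable isomorphisms}
\end{gathered}\right\}
\simeq
\left\{\begin{gathered}
\text{Borel non-Archimedean standard Borel groupoids} \\
\text{admitting a Haar system of ideals} \\
\text{Borel functors} \\
\text{Borel natural transformations}
\end{gathered}\right\}.
\]
\end{theorem}

\subsection{Connections to other work}

The model for Theorem~\ref{thm:main} is the Mackey--Weil theorem \cite{Ma}, which recovers a group topology from an invariant measure class, and its extension to measured groupoids by Ramsay \cite{Ra}.
On the category side, Solecki--Srivastava \cite{SS} recover a Polish group from a one-sided invariant topology.
The closest earlier result is Chen's theorem \cite{C25} that (iii) holds when the fibers of $G$ are \emph{given} invariant, uniformly Borel quasi-Polish topologies.
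In \cite[\S1.6, \S3.7]{C25}, he proposes as a conjecture that ideals should suffice, in several variants.
Theorem~\ref{thm:main} proves the ``strongly ccc'' variant.

Idealistic equivalence relations go back to Kechris--Louveau \cite{KL}, whose definition includes the ccc but has no parameter space $Z$ in (H2).
Whether they are all bireducible with orbit equivalence relations is a long-standing question; see \cite[Question~1.1]{CMR}.
Corollary~\ref{cor:er} answers it for Borel relations under the parametrized definition; see Remark~\ref{rmk:open} for the original one.
The conclusion was known for relations already reducible to a Borel orbit equivalence relation \cite{CMR}.
It fails for analytic relations, by an example of Becker; see \cite{CMR}, \cite{KLS}.
For abelian Borel subgroups of Polish groups, Corollary~\ref{cor:group} follows from a theorem of Solecki \cite{So} together with \cite{KL}.

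Our main step is a Pettis theorem for arbitrary Haar systems: a convolution of four Borel sets is ``open'' (Theorem~\ref{thm:pettis}).
Openness is expressed as in \cite{C25}, by asking that preimages under multiplication be countable unions of Borel boxes.
The idea of using a chain condition to make ``$gA \cap hB$ is positive'' behave like a stable relation comes from Hrushovski's stabilizer theorem \cite{Hr}.
In place of saturated models, we use fiber products of spaces of Gandy--Harrington generic filters (Sections~\ref{sec:filters} and~\ref{sec:generic}).
The passage from generic statements to countable Borel covers follows \cite{KST}.

\section{Preliminaries on groupoids and category}
\label{sec:prelim}

The product $gh$ is defined when $\dom g = \cod h$.
We write $G^{(n)}$ for the set of composable $n$-tuples, and $\mu : G^{(n)} \to G$ for multiplication.
A \defn{box} is a set $(B_1 \times \dots \times B_n) \cap G^{(n)}$; its image under $\mu$ is $B_1 \dotsm B_n$.
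A \defn{Borel equivalence} is a pair of Borel functors, inverse to each other up to Borel natural isomorphisms.

Given a Haar system of ideals, we call a Borel subset of $G^x$ \defn{null} if it is in $I_x$, and \defn{positive} otherwise.
We write $\subseteq^*$ for inclusion modulo null sets, and $\exists^*$ for ``for a positive set of''.
The \defn{convolution} of Borel sets $A, B \subseteq G$ is
\[
A * B := \{g \mid A \cap gB^{-1} \text{ is positive}\} = \{g \mid \exists^* a \in G^{\cod g}\, (a \in A \text{ and } a^{-1}g \in B)\} \subseteq AB.
\]
It is Borel by (H2).
The word \defn{generic} always refers to Baire category, never to the ideals $I_x$.

Besides standard facts from \cite{K} and basic effective descriptive set theory, we use the following.
\begin{enumerate}[label=(F\arabic*)]
\item \label{f:unif}
(Large section uniformization, \cite[18.6]{K} in its corrected form with parameters.)
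If $x : Z \to X$ and $B \subseteq Z \times G$ are Borel, and each $(B_z)^{x(z)}$ is positive, then there is a Borel $h : Z \to G$ with $h(z) \in (B_z)^{x(z)}$.

\item \label{f:js}
(Judah--Shelah \cite{JS}; see also \cite{JRS}.)
A preorder is \emph{Suslin} if its domain, order and incompatibility relation are analytic.
A ccc Suslin preorder remains ccc in every forcing extension.
Consequently, any finite-support product of ccc Suslin preorders is ccc.

\item \label{f:lec}
(Lecomte \cite{Le}, extending \cite{KST}.)
Let $V$ be standard Borel, $2 \le n < \omega$, and let $\mathcal H \subseteq V^n$ be analytic and contain no constant tuple.
Call $N \subseteq V$ \emph{independent} if $N^n \cap \mathcal H = \emptyset$.
Then either $V$ is a countable union of Borel independent sets, or there is a Borel $\phi : n^\N \to V$ which maps no nonmeager Borel set to an independent set.

\item \label{f:ku}
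(Kuratowski--Ulam; see \cite[Appendix~A]{MT}.)
Let $f : Z \to B$ be a continuous open map of Polish spaces.
Then preimages of meager sets are meager, and a comeager subset of $Z$ is comeager in $f^{-1}(b)$ for generic $b$.

\item \label{f:qpol}
(See \cite{dB}, \cite[\S2]{C24}.)
Closed subspaces and continuous open $T_0$ images of quasi-Polish spaces are quasi-Polish, and regular quasi-Polish spaces are Polish.
The fiberwise category quantifiers of a continuous open map between quasi-Polish spaces preserve Borel sets, also with parameters.
\end{enumerate}

The next lemma is the form in which we use the ccc most of the time.

\begin{lemma}[stability]
\label{lem:stab}
For $i = 0, 1$, let $\pi_i : J \to Z_i$ and $p_i : Z_i \to B$ be continuous open maps of Polish spaces, with $p_0\pi_0 = p_1\pi_1$ and $J \ne \emptyset$.
For each $b \in B$ let $\mathbb P_b$ be a ccc preorder, and for each $z \in Z_i$ let $D_i(z) \subseteq \mathbb P_{p_i(z)}$ be downward-closed.
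Put
\[
R := \{(z_0,z_1) \in Z_0 \times_B Z_1 \mid D_0(z_0) \cap D_1(z_1) \ne \emptyset\}.
\]
If $(\pi_0 j, \pi_1 j) \in R$ for generic $j \in J$, then $R$ is nonmeager in $Z_0 \times_B Z_1$.
\end{lemma}
\begin{proof}
Suppose $R$ is meager.
The map $\pi_0 \times \pi_1 : J \times_B J \to Z_0 \times_B Z_1$ is open, since it takes $U \times_B U'$ onto $\pi_0(U) \times_B \pi_1(U')$.
So by \ref{f:ku}, there is a nonempty fiber $J_b$ such that $(\pi_0 j, \pi_1 j) \in R$ for generic $j \in J_b$, while $(\pi_0 j, \pi_1 j') \notin R$ for generic $(j,j') \in J_b^2$.
In particular, $J_b$ has no isolated points.
By Mycielski's theorem \cite[19.1]{K}, there is an uncountable $C \subseteq J_b$ such that for $j, j' \in C$, we have $(\pi_0 j, \pi_1 j') \in R$ iff $j = j'$.
Choose $s_j \in D_0(\pi_0 j) \cap D_1(\pi_1 j)$ for $j \in C$.
A common lower bound of $s_j, s_{j'}$ lies in $D_0(\pi_0 j) \cap D_1(\pi_1 j')$.
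Hence the $s_j$ form an uncountable antichain in $\mathbb P_b$, a contradiction.
\end{proof}

\section{Spaces of generic filters}
\label{sec:filters}

In Sections~\ref{sec:filters}--\ref{sec:pettis}, we fix a standard Borel groupoid $G$ with a Haar system of ideals, and Borel sets $A_1, \dots, A_4 \subseteq G$.

Identify $G$ with a closed subset of $\N^\N$, in such a way that $\dom, \cod : G \to G$ are continuous.
Separately, identify $G^{(2)}$ with a closed subset of $\N^\N$, in such a way that $\mu$ and both projections to $G$ are continuous.
Let $\cD$ be a countable algebra of Borel subsets of $G^{(2)}$ containing the basic clopen sets.
We also require $\cD$ to contain $\{(e,a) \mid a \in A\}$ whenever $A$ is a basic clopen subset of $G$, the $\dom$-preimage of one, or one of the $A_j^{\pm1}$.
For $D \in \cD$, put $D_e := \{a \mid (e,a) \in D\} \subseteq G^{\dom e}$.

\begin{definition}
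Let $\cS_x$ be the set of finite lists $(g_j,e_j,D_j)_{j<m}$, with $g_j \in G^x$, $\dom e_j = \dom g_j$ and $D_j \in \cD$, such that the set
\[
S = G^x \cap \bigcap_{j<m} g_j \cdot (D_j)_{e_j}
\]
is positive.
We identify a list with this set when convenient, and preorder $\cS_x$ by $\subseteq^*$.
Two elements are compatible iff their intersection is positive.
The groupoid acts on lists by left multiplication of the $g_j$.

Let $\cP_x$ be the set of sequences $\bar S = (S_i)_{i \in \N}$ in $\cS_x$, all but finitely many terms of which are the empty list, ordered coordinatewise.
Put $\cP := \bigsqcup_x \cP_x$.
\end{definition}

By (H2), $\cP$ is a standard Borel space on which the order, compatibility, and the action of $G$ are Borel.
By (H3) and \ref{f:js}, each $\cP_x$ is ccc.
The finitely supported permutations of $\N$ act on $\cP$, commuting with $G$.

Fix any real parameter in which all of the above data are $\Delta^1_1$, uniformly in $D \in \cD$.
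We suppress this parameter, so that there are only countably many $\Sigma^1_1$ sets.

\begin{definition}
Let $\cQ$ be a $\Delta^1_1$ set with a $\Sigma^1_1$ preorder.
A \defn{condition} is a downward-closed $\Sigma^1_1$ subset of $\cQ$.
Let $Z(\cQ)$ be the set of maximal filters of nonempty conditions, with basic open sets $[\alpha] := \{u \mid \alpha \in u\}$.
\end{definition}

A filter is maximal iff each condition either belongs to it or is disjoint from one of its members.
Hence $Z(\cQ)$ is a $G_\delta$ subspace of Cantor space, so is Polish; and $[\alpha] \ne \emptyset$ iff $\alpha \ne \emptyset$.

\begin{lemma}
\label{lem:open}
Let $\pi : \cQ \to \cQ'$ be a monotone $\Delta^1_1$ map, such that whenever $r \le \pi(q)$, there is $q' \le q$ with $\pi(q') \le r$.
Then $u \mapsto \{\beta \mid \pi^{-1}(\beta) \in u\}$ is a continuous open map $Z(\cQ) \to Z(\cQ')$, taking $[\alpha]$ onto $[{\downarrow}\pi(\alpha)]$, where $\downarrow$ denotes downward closure.
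\end{lemma}
\begin{proof}
The hypothesis gives that $\alpha$ meets $\pi^{-1}(\beta)$ iff ${\downarrow}\pi(\alpha)$ meets $\beta$.
Also, if $\alpha \in u$, then ${\downarrow}\pi(\alpha)$ is in the image filter.
Thus the image filter is maximal, and continuity is clear.
If $u' \in [{\downarrow}\pi(\alpha)]$, then the conditions $\alpha \cap \pi^{-1}(\beta)$ for $\beta \in u'$ are nonempty and directed.
Any maximal filter containing them lies in $[\alpha]$ and maps to $u'$.
\end{proof}

\begin{definition}
A \defn{space over $X$} is a $\Delta^1_1$ set $\Gamma$ with a $\Delta^1_1$ map $\xi : \Gamma \to X$.
We give $\Gamma$ the discrete order, and put
\[
\cP_\Gamma := \{(\gamma,\bar S) \mid \bar S \in \cP_{\xi(\gamma)}\},
\qquad
\cZ_\Gamma := Z(\cP_\Gamma),
\qquad
\cZ := \cZ_X = Z(\cP),
\]
where $(\gamma,\bar S) \le (\gamma',\bar S')$ means $\gamma = \gamma'$ and $\bar S \le \bar S'$.
Finally, let $\bar S \preceq \bar T$ mean that $g\bar S \le \bar T$ for some $g \in G$, and put $\cY := Z(\cP,\preceq)$.
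Thus the conditions for $\cY$ are the $G$-invariant conditions in $\cP$.
\end{definition}

Lemma~\ref{lem:open} gives continuous open maps
\[
\cZ_\Gamma \to \cZ \to \cY,
\qquad
\cZ_\Gamma \to Z(\Gamma) \to Z(X).
\]
By the basic property of Gandy--Harrington forcing (see \cite{HKL}), the intersection of a generic $t \in Z(\Gamma)$ is a single point $\gamma(t)$.
For generic $u \in \cZ_\Gamma$, we write $\gamma(u)$ for the point determined by its image in $Z(\Gamma)$.

\begin{lemma}
\label{lem:points}
For generic $u \in \cZ_\Gamma$ and each $i$, there is a unique $a_i(u) \in G$ such that for all basic clopen $C \subseteq G$, we have $a_i(u) \in C$ iff the condition ``$S_i \subseteq^* C$'' is in $u$.
Moreover:
\begin{enumerate}[label=(\alph*)]
\item $\dom a_0(u)$ is determined by the image of $u$ in $\cY$, independently of $\Gamma$.
\item Let $e : \Gamma \to G$ be $\Delta^1_1$ with $\dom e(\gamma) = \xi(\gamma)$.
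Then $(\gamma,\bar S) \mapsto e(\gamma)\bar S$ induces a continuous open map $e_* : \cZ_\Gamma \to \cZ$ over $\cY$.
For generic $u$, we have $\cod a_i(u) = \xi(\gamma(u))$ and
\[
a_i(e_* u) = e(\gamma(u))\, a_i(u).
\]
\end{enumerate}
\end{lemma}
\begin{proof}
The basic clopen sets of each length partition $G$, and every positive set has positive intersection with one of them.
So a generic $u$ contains exactly one of the corresponding conditions for each length.
These clopen sets are nested and meet the closed set $G$, so they determine $a_i(u)$.

(a) For basic clopen $C$, the condition ``$S_0 \subseteq^* \dom^{-1}(C)$'' is $G$-invariant.
By continuity of $\dom$, it belongs to $u$ if $\dom a_0(u) \in C$.
Disjoint $C$ give disjoint conditions.

(b) The first statement follows from Lemma~\ref{lem:open}, since $\bar S$ and $e(\gamma)\bar S$ belong to the same invariant conditions.
As above, the conditions ``$S_i \subseteq^* D_{e(\gamma)}$'', for basic clopen $D \subseteq G^{(2)}$, determine a point $(e',a') \in G^{(2)}$ for generic $u$.
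Let $C$ be a basic clopen neighborhood of $e'$, $a'$, or $e'a'$.
By continuity, for small enough $D \ni (e',a')$, the condition ``$S_i \subseteq^* D_{e(\gamma)}$'' implies, respectively,
\[
e(\gamma) \in C, \qquad S_i \subseteq^* C, \qquad e(\gamma)S_i \subseteq^* C.
\]
Thus $e' = e(\gamma(u))$, $a' = a_i(u)$, and $e'a' = a_i(e_*u)$.
\end{proof}

The functions $\gamma, a_i$ are continuous on a comeager $G_\delta$ set.
So the preimages of analytic sets under them have the Baire property.

\section{Generic morphisms}
\label{sec:generic}

\begin{definition}
For conditions $\alpha \subseteq \cP_\Gamma$ and $\beta \subseteq \cP$, put
\[
W_\Gamma(\alpha,\beta) := \{(\gamma,e) \mid \dom e = \xi(\gamma) \text{ and } \exists \bar S\, ((\gamma,\bar S) \in \alpha \text{ and } e\bar S \in \beta)\} \subseteq \Gamma \times_X G.
\]
We call these $\Sigma^1_1$ sets \defn{basic}.
For $\Gamma = X$, we regard them as subsets $W(\alpha,\beta)$ of $G$.
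\end{definition}

\begin{lemma}
\label{lem:basic}
\leavevmode
\begin{enumerate}[label=(\alph*)]
\item Each point of $W_\Gamma(\alpha,\beta) \cap W_\Gamma(\alpha',\beta')$ lies in $W_\Gamma(\alpha \cap \sigma\alpha', \beta \cap \sigma\beta')$ for some finitely supported permutation $\sigma$, and the latter set is contained in the intersection.
Thus the basic sets form a basis for a topology.
\item If $W \subseteq G$ is basic and $K \subseteq G$ is $\Sigma^1_1$, then $W^{-1}, KW, WK$ are basic.
\item If $W \subseteq G$ is basic, $N \subseteq \Gamma$ is $\Sigma^1_1$, and $g : \Gamma \to G$ is $\Delta^1_1$ with $\cod g(\gamma) = \xi(\gamma)$, then $\{(\gamma,e) \mid \gamma \in N,\ eg(\gamma) \in W\}$ is basic.
\item $A_1 * A_2$ and $A_3 * A_4$ are basic.
\end{enumerate}
\end{lemma}
\begin{proof}
(a) Take witnesses $\bar S, \bar S'$ which are trivial from the $m$th term on, and let $\sigma$ exchange $[0,m)$ with $[m,2m)$.
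Then $(S_0, \dots, S_{m-1}, S'_0, \dots, S'_{m-1})$ is a witness below both $\bar S$ and $\sigma\bar S'$.
For the inclusion, note that $W_\Gamma(\sigma\alpha',\sigma\beta') = W_\Gamma(\alpha',\beta')$.

(b) We have $W(\alpha,\beta)^{-1} = W(\beta,\alpha)$ and $K\,W(\alpha,\beta) = W(\alpha,K\beta)$.

(c) If $W = W(\alpha,\beta)$, replace $\alpha$ with $\{(\gamma,\bar S) \mid \gamma \in N,\ g(\gamma)^{-1}\bar S \in \alpha\}$.

(d) $A_1 * A_2 = W(\text{``}S_0 \subseteq^* A_2^{-1}\text{''}, \text{``}S_0 \subseteq^* A_1\text{''})$, and similarly for $A_3 * A_4$.
\end{proof}

Consider the Polish spaces
\[
\Lambda_\Gamma := \cZ_\Gamma \times_\cY \cZ, \qquad \Lambda := \Lambda_X,
\]
with basic open sets $[\alpha,\beta] := [\alpha] \times_\cY [\beta]$.
Computing the images of $[\alpha], [\beta]$ in $\cY$ via Lemma~\ref{lem:open}, we get
\begin{equation}
\label{eq:nonempty}
[\alpha,\beta] \ne \emptyset \iff W_\Gamma(\alpha,\beta) \ne \emptyset.
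\end{equation}
Both projections from $\Lambda_\Gamma$ are open.
So by Lemma~\ref{lem:points}, a generic $\lambda = (u,v) \in \Lambda_\Gamma$ determines a point of $\Gamma \times_X G$:
\[
\gamma(\lambda) := \gamma(u), \qquad e(\lambda) := a_0(v)\,a_0(u)^{-1}.
\]
We now show that this point realizes the filter from which it was built.

\begin{lemma}
\label{lem:self}
For generic $\lambda = (u,v) \in \Lambda_\Gamma$:
\begin{enumerate}[label=(\alph*)]
\item if $\lambda \in [\alpha,\beta]$, then $(\gamma(\lambda),e(\lambda)) \in W_\Gamma(\alpha,\beta)$;
\item $e(\lambda) = a_i(v)\,a_i(u)^{-1}$ for all $i$.
\end{enumerate}
\end{lemma}
\begin{proof}
Regard $\Gamma \times_X G$ as a space over $X$ via $(\gamma,e) \mapsto \xi(\gamma)$, and put $J := \cZ_{\Gamma \times_X G}$.
The maps $(\gamma,e,\bar S) \mapsto (\gamma,\bar S)$ and $(\gamma,e,\bar S) \mapsto e\bar S$ induce open maps $\pi_0 : J \to \cZ_\Gamma$ and $\pi_1 : J \to \cZ$ over $\cY$.
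Suppose $[\alpha,\beta] \ne \emptyset$.
By \eqref{eq:nonempty}, the open set
\[
J_{\alpha,\beta} := \pi_0^{-1}[\alpha] \cap \pi_1^{-1}[\beta] = [\{(\gamma,e,\bar S) \mid (\gamma,\bar S) \in \alpha,\ e\bar S \in \beta\}]
\]
is nonempty.
A generic $j \in J_{\alpha,\beta}$ determines a point $(\gamma,e)$ of $\Gamma \times_X G$, and by Lemma~\ref{lem:points},
\begin{equation}
\label{eq:joining}
(\gamma,e) \in W_\Gamma(\alpha,\beta), \qquad \gamma(\pi_0 j) = \gamma, \qquad a_i(\pi_1 j) = e\,a_i(\pi_0 j).
\end{equation}

(a) Apply Lemma~\ref{lem:stab} to $J_{\alpha,\beta}$, $[\alpha]$, $[\beta]$ over $\cY$.
For $b \in \cY$, take $\mathbb P_b := \cP_y$, where $y$ is the object determined by $b$ as in Lemma~\ref{lem:points}(a).
Put
\[
D_0(u) := \{\bar T \mid (\gamma(u), a_0(u)\bar T) \in \alpha\},
\qquad
D_1(v) := \{\bar T \mid a_0(v)\bar T \in \beta\}.
\]
(Here and below, at the exceptional points where the data are undefined, we take $\mathbb P_b$ trivial and $D_i$ empty.)
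These two sets meet iff $(\gamma(u),e(u,v)) \in W_\Gamma(\alpha,\beta)$.
By \eqref{eq:joining}, the hypothesis of Lemma~\ref{lem:stab} holds.
So the conclusion of (a) holds on a nonmeager subset of $[\alpha,\beta]$.
The same applies to all $\alpha' \subseteq \alpha$ and $\beta' \subseteq \beta$ with $[\alpha',\beta'] \ne \emptyset$, and $W_\Gamma(\alpha',\beta') \subseteq W_\Gamma(\alpha,\beta)$.
By the Baire property, it holds on a comeager subset of $[\alpha,\beta]$.

(b) The function $f := a_0^{-1}a_i$ is continuous on comeager sets $C \subseteq \cZ_\Gamma$ and $C' \subseteq \cZ$.
Suppose $(u,v) \in C \times_\cY C'$ and $f(u) \ne f(v)$.
Then there is $[\alpha,\beta] \ni (u,v)$ such that $f(C \cap [\alpha])$ and $f(C' \cap [\beta])$ are disjoint.
But generic $j \in J_{\alpha,\beta}$ has $\pi_0 j \in C$, $\pi_1 j \in C'$, and $f(\pi_0 j) = f(\pi_1 j)$ by \eqref{eq:joining}.
So $f(u) = f(v)$ generically, which is (b).
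\end{proof}

\begin{proposition}
\label{prop:box}
Let $R \subseteq \Gamma \times_X G$ be basic and nonempty.
Then there are a $\Sigma^1_1$ set $N \subseteq \Gamma$ and a basic $E \subseteq G$ such that $N \times_X E$ is nonempty, and each of its nonempty basic subsets meets $R$.
\end{proposition}
\begin{proof}
Map $\Lambda \to \cZ \to Z(X)$ via the first coordinate, and put $\Pi := Z(\Gamma) \times_{Z(X)} \Lambda$.
A generic $(t,\lambda) \in \Pi$ determines $(\gamma(t),e(\lambda)) \in \Gamma \times_X G$.
For a basic set $R'$, let $\widetilde{R'} \subseteq \Pi$ be its preimage under this map.
We have open maps $\Lambda_\Gamma \to Z(\Gamma)$ and $\Lambda_\Gamma \to \Lambda$ over $Z(X)$, which preserve $\gamma$ and $e$ respectively.

We claim that if $R' = W_\Gamma(\alpha,\beta)$ is nonempty, and these maps take $[\alpha,\beta]$ into open sets $Z_0 \subseteq Z(\Gamma)$ and $Z_1 \subseteq \Lambda$, then $\widetilde{R'}$ is nonmeager in $Z_0 \times_{Z(X)} Z_1$.
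Indeed, apply Lemma~\ref{lem:stab} with $J := [\alpha,\beta]$.
For $b \in Z(X)$ determining the object $x$, take $\mathbb P_b := \cP_x$, and put
\[
D_0(t) := \{\bar S \mid (\gamma(t),\bar S) \in \alpha\},
\qquad
D_1(\lambda) := \{\bar S \mid e(\lambda)\bar S \in \beta\}.
\]
The hypothesis of that lemma is Lemma~\ref{lem:self}(a).

By the claim, $\widetilde R$ is comeager in some nonempty basic open set
\[
O = [N] \times_{Z(X)} [\alpha_1,\beta_1] \subseteq \Pi.
\]
Put $E := W(\alpha_1,\beta_1)$.
By Lemma~\ref{lem:self}(a), a generic point of $O$ yields a point of $N \times_X E$.
We have $N \times_X E = W_\Gamma(\alpha_2,\beta_1)$, where $\alpha_2 := \{(\gamma,\bar S) \mid \gamma \in N,\ \bar S \in \alpha_1\}$.
By Lemma~\ref{lem:basic}(a), each nonempty basic subset of $N \times_X E$ contains a nonempty $R' = W_\Gamma(\alpha,\beta)$ with $\alpha \subseteq \alpha_2$ and $\beta \subseteq \beta_1$.
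By the claim again, $\widetilde{R'}$ is nonmeager in $O$, so meets $\widetilde R$.
Hence $R'$ meets $R$.
\end{proof}

The second consequence of Lemma~\ref{lem:self} will make our topology Hausdorff.

\begin{proposition}
\label{prop:sep}
Every nonempty $\Sigma^1_1$ set $K \subseteq G \setminus X$ meets a set $PQ \subseteq G \setminus X$ with $P, Q$ basic.
\end{proposition}
\begin{proof}
We first note the following, for Borel $C \subseteq G$.
\begin{quote}
$(*)$ If $e \in C$ generically on $[\alpha_0,\beta_0] \subseteq \Lambda$, and $e \notin C$ generically on $[\alpha_1,\beta_1] \subseteq \Lambda$, then $W(\alpha_0,\beta_0) \cap W(\alpha_1,\beta_1) = \emptyset$.
\end{quote}
Otherwise, by Lemma~\ref{lem:basic}(a) and \eqref{eq:nonempty}, $[\alpha_0,\beta_0]$ meets $\sigma[\alpha_1,\beta_1]$ for some $\sigma$.
But $\sigma$ acts on $\Lambda$ by a homeomorphism which permutes the $a_i$, and so preserves $e$ generically by Lemma~\ref{lem:self}(b).
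This is a contradiction.

Now let $\Gamma := K'$ be any $\Delta^1_1$ set with $K \subseteq K' \subseteq G \setminus X$, with $\xi := \cod$.
The maps $(k,\bar S) \mapsto \bar S$ and $(k,\bar S) \mapsto k^{-1}\bar S$ induce open maps $\phi_0, \phi_1 : \Lambda_\Gamma \to \Lambda$.
By Lemma~\ref{lem:points}(b), for generic $\lambda$,
\[
e(\phi_0\lambda) = e(\lambda) \ne e(\lambda)\gamma(\lambda) = e(\phi_1\lambda).
\]
So there are a clopen $C \subseteq G$ and a nonempty $[\alpha,\beta]$, with $\alpha$ lying over $K$, on which generically $e\phi_0 \in C$ and $e\phi_1 \notin C$.
We have $\phi_i[\alpha,\beta] = [\alpha_i,\beta]$, where $\alpha_0, \alpha_1$ are the images of $\alpha$ under the two maps above.
Since the $\phi_i$ are continuous and open, $(*)$ applies to these two sets.
Thus the sets $E_i := W(\alpha_i,\beta)$ are disjoint, i.e., $E_0^{-1}E_1 \subseteq G \setminus X$.
Any $(k,e) \in W_\Gamma(\alpha,\beta)$ has $k \in K$, $e \in E_0$ and $ek \in E_1$, whence $k \in E_0^{-1}E_1$.
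\end{proof}

\section{Pettis's theorem for convolutions}
\label{sec:pettis}

\begin{definition}
A Borel set $U \subseteq G$ is \defn{Pettis open} if for each $n \ge 2$, the set $\mu^{-1}(U) \subseteq G^{(n)}$ is a countable union of Borel boxes.
We write
\[
\ang{A_1,A_2,A_3,A_4} := (A_1 * A_2) * (A_3 * A_4) \subseteq A_1A_2A_3A_4.
\]
\end{definition}

\begin{theorem}
\label{thm:pettis}
The set $G \setminus X$ is Pettis open, as is $\ang{A_1,A_2,A_3,A_4}$ for any Borel $A_1, \dots, A_4 \subseteq G$.
\end{theorem}

Fix $n \ge 2$, and let $g_1, \dots, g_n : G^{(n)} \to G$ be the projections.
Call $N \subseteq G^{(n)}$ \defn{$U$-independent} if $g_1(N) \dotsm g_n(N) \subseteq U$.
If $U$ is $\Delta^1_1$, then each $U$-independent $\Sigma^1_1$ set lies in a $\Delta^1_1$ box contained in $\mu^{-1}(U)$.
To see this, enlarge the factors one at a time by separation; for instance, $g_1(N)$ is disjoint from the $\Sigma^1_1$ set $(G \setminus U)g_n(N)^{-1} \dotsm g_2(N)^{-1}$.

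\begin{lemma}
\label{lem:cover}
Let $U \subseteq G$ be $\Delta^1_1$ and $K \subseteq U$ be $\Sigma^1_1$.
Suppose that every nonempty $\Sigma^1_1$ subset of $K$ meets a set $PQ \subseteq U$ with $P, Q$ basic.
Then $\mu^{-1}(K) \subseteq G^{(n)}$ is covered by countably many Borel boxes contained in $\mu^{-1}(U)$.
\end{lemma}
\begin{proof}
Let $N$ be the set of tuples in $\mu^{-1}(K)$ which lie in no $\Delta^1_1$ box contained in $\mu^{-1}(U)$.
This set is $\Sigma^1_1$, since containment of a box in $\mu^{-1}(U)$ is $\Pi^1_1$ in its code.
Suppose $N \ne \emptyset$.
We will find a nonempty $U$-independent $\Sigma^1_1$ subset of $N$, which is a contradiction.

Choose basic $P, Q$ with $PQ \subseteq U$ and $N_n := N \cap \mu^{-1}(PQ) \ne \emptyset$, and put $E_n := Q$.
Let $f_i := g_1 \dotsm g_i$, with $f_0 := \cod g_1$.
We construct nonempty $\Sigma^1_1$ sets $N_n \supseteq \dots \supseteq N_0$ and basic sets $E_n, \dots, E_0$ such that:
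\begin{enumerate}[label=(\roman*)]
\item for each $\gamma \in N_i$, there is $k \in P^{-1}$ with $kf_i(\gamma) \in E_i$;
\item $E_{i-1}\, g_i(N_{i-1}) \subseteq \overline{E_i}$, where the closure is in the topology of basic sets.
\end{enumerate}
Clearly (i) holds for $i = n$.
Given $N_i, E_i$ with $i \ge 1$, regard $\Gamma := G^{(n)}$ as a space over $X$ via $\xi := \cod g_i$.
The set
\[
\{(\gamma,e) \mid \gamma \in N_i,\ ef_{i-1}(\gamma)^{-1} \in P^{-1},\ eg_i(\gamma) \in E_i\}
\]
is open by Lemma~\ref{lem:basic}, and nonempty by (i).
Let $R$ be a nonempty basic subset of it, and let $N' \times_X E_{i-1}$ be given by Proposition~\ref{prop:box}.
Put
\[
N_{i-1} := \{\gamma \in N' \mid \exists e \in E_{i-1}\, ((\gamma,e) \in R)\}.
\]
This is a nonempty $\Sigma^1_1$ subset of $N_i$ satisfying (i).
For (ii), let $W$ be a basic set meeting $E_{i-1}\, g_i(N_{i-1})$.
Then $\{(\gamma,e) \in N' \times_X E_{i-1} \mid eg_i(\gamma) \in W\}$ is nonempty and open, so it meets $R$.
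Hence $W$ meets $E_i$.

We may strengthen (ii) to
\begin{equation}
\label{eq:closure}
\overline{E_{i-1}}\; g_i(N_0) \subseteq \overline{E_i}.
\end{equation}
Indeed, if a basic $W$ meets the left side, then the basic set $Wg_i(N_0)^{-1}$ meets $\overline{E_{i-1}}$, hence meets $E_{i-1}$; so $W$ meets $E_i$ by (ii).

Now let $h_i \in g_i(N_0)$ be composable, with product $h$.
By (i), there is $k \in P^{-1} \cap E_0$ with $\dom k = \cod h_1$.
Applying \eqref{eq:closure} $n$ times gives $kh \in \overline Q$.
The set $P^{-1}(G \setminus U)$ is basic, and is disjoint from $Q$ because $PQ \subseteq U$.
So it does not contain $kh$, whence $h \in U$.
Thus $N_0$ is $U$-independent.
\end{proof}

For the rest of this section, put $P := A_1 * A_2$, $Q := A_3 * A_4$ and $U := P * Q$.
The remaining difficulty is that $PQ$ may be larger than $U$.
Call $y \in X$ \defn{regular} if $pq \in U$ for all $p \in P$ and $q \in Q$ with $\dom p = y = \cod q$.
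The set of regular objects is coanalytic.

\begin{lemma}
\label{lem:regular}
Let $Z$ be a nonempty Polish space and $g : Z \to U$ be Borel.
Then there are a nonmeager Borel $Z' \subseteq Z$ and a Borel $h : Z' \to P$ such that $h(z)^{-1}g(z) \in Q$ and $\dom h(z)$ is regular for all $z \in Z'$.
\end{lemma}
\begin{proof}
For $k, l \in G^x$, put $T(k,l) := kP \cap lQ^{-1} \subseteq G^x$.
By (H1),
\begin{equation}
\label{eq:T}
h \in T(k,l) \iff kA_1 \cap hA_2^{-1} \text{ and } hA_3 \cap lA_4^{-1} \text{ are both positive}.
\end{equation}
Put $x(z) := \cod g(z)$.
Since $g(z) \in U$, the set $T(x(z),g(z))$ is positive.

Suppose the lemma fails.
We construct Borel maps $h_\nu, k_\nu, l_\nu : Z \to G$ for $\nu < \omega_1$, with values at $z$ in $G^{x(z)}$, such that for each $\nu$ and generic $z$,
\[
T(k_\nu(z),l_\nu(z)) \text{ is null and contains } h_\nu(z),
\qquad
h_\nu(z) \notin \bigcup_{\rho<\nu} T(k_\rho(z),l_\rho(z)).
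\]
At stage $\nu$, use \ref{f:unif} to choose $h_\nu(z) \in T(x(z),g(z))$ outside each of the sets $T(k_\rho(z),l_\rho(z))$, $\rho < \nu$, that is null.
By assumption and the Baire property, $\dom h_\nu(z)$ is not regular for generic $z$.
By Jankov--von Neumann uniformization, we may choose witnesses $p(z) \in P$ and $q(z) \in Q$ to this, in a Borel way on a comeager set.
There, put $k_\nu := h_\nu p^{-1}$ and $l_\nu := h_\nu q$; elsewhere, use the identity at $x(z)$.
Then $T(k_\nu,l_\nu) = k_\nu(P \cap pqQ^{-1})$ is null, since $pq \notin U$, and it contains $h_\nu$.

By \eqref{eq:T}, for generic $z$, the pair
\[
\bar S_\nu(z) := \bigl(k_\nu(z)A_1 \cap h_\nu(z)A_2^{-1},\ h_\nu(z)A_3 \cap l_\nu(z)A_4^{-1}\bigr)
\]
is an element of $\cP_{x(z)}$.
For $\rho < \nu$, compatibility of $\bar S_\rho(z)$ and $\bar S_\nu(z)$ would give $h_\nu(z) \in T(k_\rho(z),l_\rho(z))$, again by \eqref{eq:T}.
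So they are incompatible on a comeager Borel set of $z$.

Let $\mathbb R$ be the finite-support product of all the $\cP_x$, for $x \in X$.
It is Suslin by (H2), and ccc by \ref{f:js}.
Force to add a Cohen point $z \in Z$.
It lies in every comeager Borel set coded in the ground model, and $\omega_1$ is preserved.
So the $\bar S_\nu(z)$ form an uncountable antichain in $\mathbb R$, as interpreted in the extension.
This contradicts \ref{f:js}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:pettis}]
For $G \setminus X$, combine Proposition~\ref{prop:sep} and Lemma~\ref{lem:cover}.

For $U = P * Q$, apply \ref{f:lec} to $V := \mu^{-1}(U) \subseteq G^{(n)}$ and
\[
\mathcal H := \{(\gamma_1, \dots, \gamma_n) \in V^n \mid g_1(\gamma_1) \dotsm g_n(\gamma_n) \text{ is defined and is not in } U\}.
\]
The independent sets are the $U$-independent ones.
In the first alternative, we are done by separation.
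Otherwise, take $\phi : n^\N \to V$ as in \ref{f:lec}, and apply Lemma~\ref{lem:regular} to $\mu\phi$, obtaining $Z'$ and $h$.
The set $X' := \dom h(Z')$ is analytic and consists of regular objects.
Thus $P' := PX'$ satisfies
\[
\mu\phi(Z') \subseteq P'Q \subseteq U.
\]
Enlarge the real parameter so that $U$ is $\Delta^1_1$ and $X'$ is $\Sigma^1_1$.
Then $P', Q$ are basic, so Lemma~\ref{lem:cover} applies to $K := P'Q$.
Hence $\phi(Z')$ is covered by countably many Borel independent sets.
One of them has nonmeager preimage, contrary to the choice of $\phi$.
\end{proof}

\section{Topological realization}
\label{sec:top}

Call a Borel set $Y \subseteq X$ \defn{conull} if $G^x \setminus \dom^{-1}(Y)$ is null for all $x$.
We write $G|Y$ for the full subgroupoid on $Y$, and $\exists^* A := \{x \in X \mid A^x \text{ is positive}\}$.

\begin{theorem}
\label{thm:top}
Let $G$ be a standard Borel groupoid with a Haar system of ideals.
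Then $G$ has a Hausdorff quasi-Polish groupoid topology generating its Borel structure.
Moreover, there is a closed conull $X_0 \subseteq X$ such that for every closed conull $X_1 \subseteq X_0$, the groupoid $G|X_1$ is open and its inclusion into $G$ is a Borel equivalence.
\end{theorem}
\begin{proof}
By Theorem~\ref{thm:pettis} and \cite[13.3, 13.5]{K}, closing off in $\omega$ steps yields a countable algebra $\cA$ of Borel subsets of $G$ such that:
\begin{enumerate}[label=(\roman*)]
\item $X \in \cA$, and $\cA$ is closed under inverses, convolutions, $\exists^*$, $\dom^{-1}$ and $\cod^{-1}$;
\item if $U$ is $G \setminus X$ or $\ang{\bar A}$ for some $\bar A \in \cA^4$, then for each $n$, the set $\mu^{-1}(U) \subseteq G^{(n)}$ is a union of boxes with sides in $\cA$;
\item $\cA$ is a basis for a Polish topology $t$ on $G$.
\end{enumerate}
The product topology from $t$ makes $G^{(4)}$ Polish.
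We identify $\bar B \in \cA^4$ with the corresponding box.
Let $\tau$ be the quotient topology on $G$ induced by $\mu : G^{(4)} \to G$.
By (ii), $G \setminus X$ and each $\ang{\bar B}$ are $\tau$-open.
Hence
\[
\Omega := \{\bar a \in G^{(4)} \mid \forall \bar B \in \cA^4\, (\bar a \in \bar B \implies \mu(\bar a) \in \ang{\bar B})\}
\]
is $G_\delta$.
We claim that
\begin{equation}
\label{eq:omega}
\mu(\Omega \cap \bar B) = \ang{\bar B} \qquad \text{for all } \bar B \in \cA^4.
\end{equation}
The inclusion $\subseteq$ holds by definition.
For the converse, fix $g$, and call a Borel set $F \subseteq \mu^{-1}(g)$ \emph{large} if
\[
\exists^* h \in G^{\cod g}\ \exists^* a \in G^{\cod g}\ \exists^* b \in G^{\dom h}\ \bigl((a,\, a^{-1}h,\, b,\, b^{-1}h^{-1}g) \in F\bigr).
\]
The non-large sets form a $\sigma$-ideal, and $\bar B \cap \mu^{-1}(g)$ is large iff $g \in \ang{\bar B}$.
So $\mu^{-1}(g) \setminus \Omega$ is a countable union of non-large sets.
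If $g \in \ang{\bar B}$, it therefore cannot contain $\bar B \cap \mu^{-1}(g)$.
This proves \eqref{eq:omega}.
In particular, $\mu(\Omega) = \ang{G,G,G,G} = G$.

If $V$ is $\tau$-open and $g \in V$, take $\bar a \in \Omega$ with product $g$, and a box $\bar a \in \bar B \subseteq \mu^{-1}(V)$.
Then $g \in \ang{\bar B} \subseteq V$.
So the sets $\ang{\bar B}$ form a basis for $\tau$, and $\mu|\Omega$ is a continuous open surjection.

Next, $\tau$ is a groupoid topology.
Inversion lifts to a homeomorphism of $G^{(4)}$, so is continuous.
For $Y \in \cA$ contained in $X$, the sets $\dom^{-1}(Y)$ and $\cod^{-1}(Y)$ are $\tau$-clopen.
Since also $\ang{\bar B} \in \cA$, it follows that $\tau$ and $t$ agree on $X$, and that $\dom, \cod$ are $\tau$-continuous.
For multiplication, suppose $gh \in \ang{\bar A}$, and take $\bar a, \bar b \in \Omega$ with products $g, h$.
By (ii) with $n = 8$, there are boxes $\bar B \ni \bar a$ and $\bar C \ni \bar b$ with $B_1 \dotsm B_4C_1 \dotsm C_4 \subseteq \ang{\bar A}$.
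Then $g \in \ang{\bar B}$, $h \in \ang{\bar C}$, and $\ang{\bar B}\ang{\bar C} \subseteq \ang{\bar A}$.

The diagonal of $G$ is $\{(g,h) \mid \cod g = \cod h,\ g^{-1}h \in X\}$.
This is closed, since $X$ is Hausdorff and closed in $G$.
So $\tau$ is Hausdorff, and hence quasi-Polish by \ref{f:qpol}.
As $\tau \subseteq t$, it generates the given Borel structure.

Finally, let $X_0$ be the set of $x \in X$ such that for all $\bar B \in \cA^4$, if $x \in \ang{\bar B}$ then $x \in \exists^*\ang{\bar B}$.
It is closed by (i).
Left translation by $g \in G^x$ is a homeomorphism $G^{\dom g} \to G^x$ preserving the ideals.
Hence $\dom g \in X_0$ iff every open neighborhood of $g$ in $G^x$ is positive.
By second-countability, $X_0$ is conull.
For closed conull $X_1 \subseteq X_0$, it follows that
\[
\cod\bigl(\ang{\bar B} \cap (G|X_1)\bigr) = X_1 \cap \exists^*\ang{\bar B},
\]
which is open in $X_1$.
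So $G|X_1$ is an open quasi-Polish groupoid.
By \ref{f:unif}, there is a Borel choice of $\epsilon_x \in G^x$ with $\dom \epsilon_x \in X_1$.
The functor $g \mapsto \epsilon_{\cod g}^{-1}\, g\, \epsilon_{\dom g}$ is inverse to the inclusion, up to the natural isomorphism $\epsilon$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
(i)$\implies$(ii) is Theorem~\ref{thm:top}.

For (ii)$\implies$(i), let $F : G \to L$ and $F' : L \to G$ form a Borel equivalence with an open quasi-Polish groupoid $L$.
Let $\epsilon_x : F'F(x) \to x$ be a Borel natural isomorphism.
Define $\phi_x : L^{F(x)} \to G^x$ by $\phi_x(k) := \epsilon_xF'(k)$.
By naturality,
\begin{equation}
\label{eq:phi}
g\,\phi_{\dom g}(k) = \phi_{\cod g}(F(g)k).
\end{equation}
Let $I_x$ consist of the Borel sets whose $\phi_x$-preimage is meager in $L^{F(x)}$.
This is a proper ccc $\sigma$-ideal, since $L^{F(x)}$ is a nonempty second-countable Baire space.
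(H1) follows from \eqref{eq:phi}, and (H2) from \ref{f:qpol}.

Every open quasi-Polish groupoid is Borel equivalent to a Polish group action \cite{C25}.
Every Borel action of a Polish group can be made continuous \cite[5.2.1]{BK}, and then its action groupoid is open Polish.
Every open Polish groupoid satisfies (iv) \cite{C19}, and (iv) is a special case of (iii).
So (ii)--(iv) are equivalent.
\end{proof}

\begin{proof}[Proofs of Corollaries~\ref{cor:group} and~\ref{cor:er}]
A Hausdorff group topology is regular, so for a group, the topology in Theorem~\ref{thm:top} is Polish.
Conversely, a Polish group has its meager ideal.

A groupoid equivalent to an equivalence relation has trivial isotropy groups, so the action given by Theorem~\ref{thm:main}(iii) is free.
The action groupoid of a free Borel action is Borel isomorphic to its orbit equivalence relation.
And a Borel equivalence between two equivalence relations is the same thing as a classwise Borel isomorphism.
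\end{proof}

\section{Groupoids of countable models}
\label{sec:models}

Recall that a topological groupoid is \defn{non-Archimedean} if each identity morphism has a neighborhood basis of open subgroupoids, which need not contain all objects.
By \eqref{eq:chen}, Theorem~\ref{thm:models} reduces to the following.

\begin{theorem}
A standard Borel groupoid $G$ is Borel equivalent to an open non-Archimedean quasi-Polish groupoid iff it is Borel non-Archimedean and has a Haar system of ideals.
\end{theorem}
\begin{proof}
($\Longleftarrow$)
Let $U \subseteq G$ be Pettis open, and write $\mu^{-1}(U) \subseteq G^{(2)}$ as a union of Borel boxes $B_m \times C_m$.
Put $c(a) := 0$ if $\cod a \notin U$.
Otherwise $aa^{-1} \in U$, and we put $c(a) := m+1$ for the least $m$ with $(a,a^{-1}) \in B_m \times C_m$.
Let $H_U$ be given by Definition~\ref{def:na} for this $c$.
Suppose $h = ab^{-1} \in H_U$, where $c(a) = c(b)$, and $\cod h \in U$.
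Then $c(a) = c(b) = m+1$ for some $m$, whence $h \in B_mC_m \subseteq U$ and $\dom h = \cod b \in U$.
Thus $H_U \cap \cod^{-1}(U)$ is a subgroupoid contained in $U$.

In the proof of Theorem~\ref{thm:top}, we may require in addition that $H_U \in \cA$ for each $U = \ang{\bar A}$ with $\bar A \in \cA^4$.
Put $Y_U := \exists^* H_U$, a clopen $H_U$-invariant subset of $X$.
A coset $gH_U$ is positive iff $\dom g \in Y_U$.
Since $H_U$ has countable index, $Y_U$ is conull.
The restriction $H'_U := H_U|Y_U$ satisfies $H_U * H_U = H'_U = H'_U * H'_U$.
So $H'_U = \ang{H_U,H_U,H_U,H_U}$ is open.

Let $X_1 := X_0 \cap \bigcap_U Y_U$, which is closed and conull.
For $x \in X_1 \cap U$, the set $H'_U \cap \cod^{-1}(U) \cap (G|X_1)$ is an open subgroupoid of $G|X_1$ containing $x$ and contained in $U$.
Hence $G|X_1$ is non-Archimedean, and Theorem~\ref{thm:top} completes the proof.

($\Longrightarrow$)
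A Haar system exists by Theorem~\ref{thm:main}.
Let $F : G \to L$ and $\phi_x$ be as in its proof, now with $L$ non-Archimedean.
Multiplication in $L$ is continuous and open.
So $L$ has a countable basis of sets $O_m = V_mS_m$, where $V_m$ is an open subgroupoid and $S_m$ is open.

Given Borel $c : G \to \N$, let $\ell(x)$ be the least pair $(m,i)$, in some fixed enumeration, such that $O_m^{F(x)}$ is nonempty and $c\phi_x = i$ on a comeager subset of it.
Such a pair exists by the Baire property, and $\ell$ is Borel by \ref{f:qpol}.
Note that $F(x) \in V_m$ for this $m$.
Thus
\[
H := \{h \in G \mid \exists m, i\, (\ell(\dom h) = \ell(\cod h) = (m,i) \text{ and } F(h) \in V_m)\}
\]
is a Borel subgroupoid containing $X$.
The coset of $g \in G^x$ is determined by the pair $\ell(\dom g) = (m,i)$ together with $F(g)V_m$.
For each $m$, the cosets of $V_m$ are disjoint open subsets of the second-countable space $L^{F(x)}$.
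So $H$ has countable index.

Finally, let $h : y \to x$ be in $H$, with $\ell(x) = \ell(y) = (m,i)$.
Left translation by $F(h)$ is a homeomorphism $O_m^{F(y)} \to O_m^{F(x)}$.
So for generic $k \in O_m^{F(y)}$, both $b := \phi_y(k)$ and $a := \phi_x(F(h)k)$ have color $i$.
By \eqref{eq:phi}, $h = ab^{-1}$.
\end{proof}

\begin{remark}
\label{rmk:open}
Two variants of the conjecture in \cite{C25} are not settled here.
First, we do not know whether (H3) may be omitted; we used it in Lemmas~\ref{lem:stab} and~\ref{lem:regular}.
Second, we used the parameters in (H2), already to see that convolutions are Borel.
We do not know whether Corollary~\ref{cor:er} holds for the parameter-free definition in \cite{KL}.

It does hold after inflating the classes.
Let $E'$ be the product of a Borel equivalence relation $E$ on $X$ with the one-class relation on $2^\N$.
If $E'$ is ccc-idealistic in the parameter-free sense, then pushing its ideals forward to $X$ gives a Haar system on $E$, because the coordinate in $2^\N$ can serve as the parameter.
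Thus $E$ is classwise Borel isomorphic to the orbit equivalence relation of a free Polish group action iff $E'$ is idealistic in the original sense of Kechris--Louveau.
\end{remark}

\end{document}
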